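\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbO}{{\mathbb O}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
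\newtheorem{remark}{Remark}

\begin{document}

\title[Quarter-pinched Finsler manifolds]
      {Weakly quarter-pinched\\ reversible Finsler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berger's rigidity theorem is extended to Finsler geometry. A complete,
simply connected, reversible Finsler manifold whose flag curvature
satisfies $1\le K\le4$ either has diameter greater than~$\pi/2$ and is
homeomorphic to a sphere, or has diameter~$\pi/2$ and is a
\emph{Riemannian} compact symmetric space of rank one.

In particular, the standard metrics are the only weakly quarter-pinched
reversible Finsler metrics on the complex, quaternionic and Cayley
projective spaces of projective dimension at least two. The case
$K\equiv4$ is the rigidity theorem of Bryant and of Kim and Min.
\end{abstract}

\maketitle

\section{Introduction}

This note treats the borderline case of the sphere theorem in Finsler
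geometry. The question is whether a simply connected manifold that is
not a sphere can carry a complete \emph{reversible} Finsler metric with
flag curvature $1\le K\le4$, other than the standard Riemannian metric
of a projective space. I show that it cannot. More precisely, every
simply connected space with such a metric has diameter at least~$\pi/2$.
If the diameter is larger, the space is homeomorphic to a sphere. If it
equals~$\pi/2$, the metric is Riemannian and symmetric
(Theorem~\ref{thm: main}).

The proof has two halves. The first shows that, outside the spherical
alternative, all geodesics close at length~$\pi$ and have the Jacobi
equation of a symmetric space. The second computes the volume of such a
space in two ways, and the comparison forces each unit ball to be an
ellipsoid.

For Riemannian metrics the theorem is due to Berger~\cite{Be}, with the
injectivity radius estimate in odd dimensions supplied by Cheeger and
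Gromoll~\cite{CG} and by Klingenberg and Sakai~\cite{KS}. For reversible
Finsler metrics with \emph{strict} pinching, the sphere theorem goes
back to Dazord~\cite{Da}, and Rademacher~\cite{Ra1} proved a version for
non-reversible metrics. As far as I know, the case of weak pinching has
remained open. One obstacle is that Berger's proof rests on Toponogov's
theorem, whose Finsler versions need hypotheses beyond bounds on the
flag curvature (see~\cite{Ko}). Its place is taken here by a convexity
property of families of minimizing geodesics and by a strong minimum
principle for wave fronts.

A second obstacle is that one has to prove that a Finsler metric is
Riemannian. This is already a substantial matter when $K$ is constant.
Bryant~\cite{Br} settled that case on the $2$-sphere, using a theorem of
LeBrun and Mason, and raised the question in higher dimensions, where it
was answered by Kim and Min~\cite{KM}. Positively curved metrics whose
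geodesic reflections are isometries are also known to be Riemannian
\cite{Ki,DH,Ma}. For the weaker condition of parallel curvature, which is
the one that arises here, Foulon~\cite{Fo} proved rigidity for compact
spaces of negative curvature. The idea of combining a volume formula with
the Blaschke--Santal\'o inequality is taken from Dur\'an~\cite{Du}, Kim
and Yim~\cite{KY}, and~\cite{KM}.

The basic theory of geodesics, Jacobi fields and path spaces of Finsler
metrics will be used freely. It can be found in \cite{BCS}, \cite{Sh}
and~\cite{Ra2}.

Reversibility cannot be omitted from the rigidity statement. Whether the
spheres in the first alternative must be diffeomorphic to the standard
one is not decided here.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Jacobi fields and short loops}

Throughout, $M$ is a connected, simply connected manifold of
dimension~$n\ge2$, and $F$ is a complete Finsler metric on~$M$, smooth
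and strongly convex away from the zero section. It is assumed that
$$
F(-v)=F(v)\qquad\text{and}\qquad 1\le K\le4 .
$$
By Myers' theorem, $M$ is compact. I write $r=\pi/2$.

\subsection{Notation}
Let $\pr:\Sigma\to M$ be the unit tangent bundle, $\Psi_t$ the geodesic
flow, and $\gamma_v$ the geodesic with initial velocity~$v\in\Sigma$.
The fundamental tensor at~$v$ is~$g_v$, and $g_v(v,\cdot)$ is the
\emph{covector} of~$v$. Along a unit speed geodesic~$\gamma$, the inner
product $\la\,,\ra$ is~$g_{\gamma'}$, and a prime denotes the covariant
derivative, which preserves it. Normal Jacobi fields satisfy $J''+RJ=0$,
where $R$ is self-adjoint and $1\le R\le4$. The index form is
$$
I(V,V)=\int |V'|^2-\la RV,V\ra\,\d t .
$$

\subsection{Some consequences of $1\le K\le4$}
The following facts concern only the Jacobi equation, so their
Riemannian proofs apply.

\begin{lemma}[Comparison]\label{lem: comp}
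Let $J$ be a normal Jacobi field with $J(0)=0$.
\begin{enumerate}
\item There are no conjugate points at distance less than~$r$. If
$J(r)=0$, then $J=\sin 2t\,E$ on $[0,r]$, with $E$ parallel and $RE=4E$.
\item For $0<t<r$ one has
$2\cot 2t\,|J|^2\le\la J',J\ra\le\cot t\,|J|^2$. In particular,
$\la J',J\ra\le0$ at $t=r$.
\item A geodesic longer than~$\pi$ has index at least~$n{-}1$. \qed
\end{enumerate}
\end{lemma}

These will be needed in local coordinates. If $\xi$ is the covector of
$v\in\Sigma_x$, put $Q_{x,\xi}=\xi_l\,\Gamma^l_{ij}(x,v)\,\d x^i\d x^j$,
where $\Gamma$ is the Chern connection, and extend $Q$ to be positively
homogeneous of degree one in~$\xi$. Reversibility gives
\be\label{eq: Qodd}
Q_{x,-\xi}=-Q_{x,\xi}.
\ee
If a variation through unit speed geodesics has normal Jacobi field~$J$,
then the variation $(\delta x,\delta\xi)$ of position and covector at a
fixed time satisfies
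\be\label{eq: coord}
\delta\xi\cdot\delta x=\la J',J\ra+Q_{x,\xi}(\delta x,\delta x).
\ee

\subsection{The injectivity radius}
The next proof adapts the Riemannian arguments of \cite{CG} and~\cite{KS}.

\begin{proposition}[Injectivity radius]\label{prop: inj}
One has $\inj(M)\ge r$.
\end{proposition}

\begin{proof}
Let $c$ be a closed curve of length less than~$\pi$, based at~$p$. Cut it
into two halves of equal length, both issuing from~$p$. Since $\exp_p$ is
a local diffeomorphism on the ball $\{F<r\}$, the Gauss lemma shows that
both halves lift to this ball. Call $c$ \emph{liftable} if the two lifts
have the same endpoint. Among curves of length less than~$\pi$, this
condition is both open and closed. Curves shorter than $2\inj(M)$ are
liftable. Closed geodesics are not, since their halves lift to opposite
rays. For the same reason, a closed geodesic of length~$\pi$ is not a
limit of liftable curves if neither closed half contains a point
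conjugate to~$p$.

Suppose that $\inj(M)<r$. By Klingenberg's lemma there is a closed
geodesic~$\gamma_0$ of length $2\inj(M)$. If $n$ is even, Synge's
argument exhibits $\gamma_0$ as a limit of shorter curves. These are
liftable, which is a contradiction.

Let $n$ be odd. Take a finite-dimensional space~$\cX$ of closed broken
geodesics in which $\gamma_0$ can be joined to a constant curve~$c_0$.
The energy~$\cE$, normalized to be the squared length on geodesics, is
$C^1$ on~$\cX$ and is smooth near each closed geodesic. Let $\lambda$ be
the least level such that $c_0$ and~$\gamma_0$ lie in one component of
$\{\cE\le\lambda\}$. Then $\lambda\ge\pi^2$. Let $O$ be the component
of~$c_0$ in $\{\cE<\lambda\}$. Since $\gamma_0\notin\overline O$, the
set $\overline O$ is not open in $\{\cE\le\lambda\}$. Choose
$c\in\overline O$ that is not in its relative interior. Then
$\cE(c)=\lambda$, and $c$ has no neighborhood~$U$ for which
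$U\cap\{\cE<\lambda\}$ is connected and dense in
$U\cap\{\cE\le\lambda\}$.

Regular points do have such neighborhoods. So do critical points of
index at least~$2$, because near them there are coordinates in which
$\cE=\lambda-x_1^2-x_2^2+h(x_3,x_4,\dots)$. Hence $c$ is a closed
geodesic of index at most~$1$. Lemma~\ref{lem: comp}(3) gives
$\lambda=\pi^2$, so $c$ is a limit of liftable curves.

The holonomy of the normal bundle of~$c$ lies in $\mathrm{SO}(n{-}1)$,
and $n{-}1$ is even. If it is not $-\mathrm{id}$, it rotates some plane
by an angle $\theta\in[0,\pi)$. This gives a plane of periodic fields
with $|V'|=(\theta/\pi)|V|$, on which $I$ is negative definite. Hence the
holonomy is $-\mathrm{id}$. For each parallel unit normal field~$E$, the
fields $V=(a\cos t+b\sin t)E$ are then periodic, and
$$
I(V,V)=\int_0^\pi\bigl(1-\la RE,E\ra\bigr)(a\cos t+b\sin t)^2\,\d t .
$$
Since the index is at most~$1$, it follows that $R=\mathrm{id}$
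along~$c$. The halves of~$c$ then contain no conjugate points, so $c$ is
not a limit of liftable curves. This is a contradiction.
\end{proof}

\section{Antipodes}

Fix $p\in M$, and put $f=d(p,\cdot)$ and $B=\{f<r\}$. By
Proposition~\ref{prop: inj}, $f$ is smooth on $B\setminus\{p\}$ and every
geodesic of length~$r$ is minimizing.

For $f(x)=r$, let $S_x\subset T_x^*M$ be the set of terminal covectors of
the geodesics of length~$r$ from $p$ to~$x$. The geodesic flow identifies
it with the fiber of $\exp_p$ over~$x$ in the sphere of radius~$r$. The
first variation formula and the semiconcavity of~$f$ give, in local
coordinates,
\begin{align}
f(x+w)&=r+\min_{\xi\in S_x}\xi(w)+o(|w|),\label{eq: firstvar}\\
f(x+w)&\le r+\xi(w)+C|w|^2\qquad\text{for all }\xi\in S_x,
\label{eq: semiconc}
\end{align}
where $C$ is locally uniform in~$x$.

\subsection{Convexity}

\begin{proposition}[Convexity of the minimizing covectors]
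\label{prop: convex}
If $f(x)=r$, then the cone $\bbR_{\ge0}\,S_x$ is convex.
\end{proposition}

\begin{proof}
Let $u=\cos^2f$ on~$B$ and $u=0$ elsewhere. By
Lemma~\ref{lem: comp}(2) and~\eqref{eq: coord}, the second coordinate
derivatives of~$u$ are bounded on~$B$ near~$x$. Also, $\d u$ tends to
zero at~$\partial B$. Hence $u$ is of class $C^{1,1}$ near~$x$. By
\eqref{eq: firstvar}, the functions $\epsilon^{-2}u(x-\epsilon w)$
converge as $\epsilon\to0^+$ to $H(w)^2$, where $H$ is the support
function of the convex hull $D$ of $S_x\cup\{0\}$. Thus $H^2$ is~$C^1$.
Whenever $H(w)>0$, the face of~$D$ on which $w$ is maximal is therefore a
single point. This point is extreme and nonzero, so it lies in~$S_x$.

Consider a ray in the relative interior of the convex cone
$\bbR_{\ge0}D$, and let $\xi$ be its last point in~$D$. Some $w$ that is
not identically zero on~$D$ attains its maximum over~$D$ at~$\xi$. This
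maximum is positive, since otherwise $w$ would support the cone at a
point of its relative interior. Hence $\xi\in S_x$. Such rays are dense
in the cone and $S_x$ is compact, so every ray of the cone meets~$S_x$.
\end{proof}

\begin{definition}[Antipodes]
A point $x$ with $f(x)=r$ is an \emph{antipode of~$p$ of
multiplicity~$k$} if $S_x$ is the unit sphere of a $k$-dimensional linear
subspace of~$T^*_xM$.
\end{definition}

By Proposition~\ref{prop: convex}, $S_x$ is contractible when $x$ is not
an antipode.

\subsection{A point without antipodes}

\begin{proposition}\label{prop: sphere}
If $p$ has no antipode, then $\diam(M)>r$ and $M$ is homeomorphic
to~$S^n$.
\end{proposition}

\begin{proof}
The map $\exp_p$ takes the closed ball of radius~$r$ onto $Y=\{f\le r\}$
with contractible fibers. By the Vietoris--Begle theorem, the reduced
\v Cech cohomology of~$Y$ vanishes. In particular $Y\ne M$, so
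$\diam(M)>r$.

If $M$ is not a homotopy sphere, its first nonzero homotopy group
$\pi_j(M)$ has $2\le j\le n{-}1$. Given $\epsilon>0$, choose $p'$ not
conjugate to~$p$ with $d(p,p')<\epsilon$. By Morse theory and
Lemma~\ref{lem: comp}(3), every map of $S^{j-1}$ into the space of paths
from $p$ to~$p'$ can be deformed into the paths shorter than
$\pi+\epsilon$. By reversibility, these paths lie in
$Y_\epsilon=\{f<r+\epsilon\}$. Hence $\pi_j(Y_\epsilon)\to\pi_j(M)$ is
onto. By the Hurewicz theorem, $H^j(M;\bbF)\to H^j(Y_\epsilon;\bbF)$ is
injective for every field~$\bbF$. Passing to the direct limit as
$\epsilon\to0$ embeds $H^j(M;\bbF)$ in $\check H^j(Y;\bbF)=0$. This
contradicts $H_j(M)\ne0$.

Thus $M$ is a homotopy sphere. It is homeomorphic to~$S^n$ by the
theorems of Smale, Freedman and Perelman.
\end{proof}

\subsection{A point with an antipode}
Now let $x$ be an antipode of multiplicity~$k$, and let $N\subset T_xM$
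be the annihilator of~$S_x$. Choose coordinates
$(y,z)\in\bbR^{n-k}\times\bbR^k$ centered at~$x$ such that $S_x$ lies in
the span of the~$\d z^i$. Since $S_x=-S_x$, the geodesic $\gamma$ that
has covector $\xi\in S_x$ at time~$r$ satisfies
$\gamma(0)=\gamma(\pi)=p$.

\begin{proposition}[Curvature along the loops]\label{prop: curv}
Let $E$ be a parallel normal field along such a geodesic. On $[0,\pi]$,
one has $RE=E$ if $E(r)\in N$, and $RE=4E$ if $E(r)\perp N$.
\end{proposition}

\begin{proof}
By~\eqref{eq: semiconc}, there is a constant $c>0$ such that
\be\label{eq: cone}
f(y,z)\le r-c|z|+C|y|^2
\ee
near~$x$. As points of~$B$ tend to~$x$, the covectors $\d f$ accumulate
only on~$S_x$. Hence $\partial f/\partial z\ne0$ on~$B$ near~$x$. Fix a
small $\epsilon>0$. For all sufficiently small~$y$, \eqref{eq: cone}
shows that $f(y,\cdot)$ attains its maximum over $|z|\le\epsilon$ at an
interior point~$z_y$. The point $(y,z_y)$ cannot lie in~$B$. Therefore
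\be\label{eq: ridge}
f(y,z_y)\ge r\qquad\text{and}\qquad |z_y|=O(|y|^2).
\ee

Suppose that $E(r)\in N$, and put $V=\sin t\,E$. Embed $\gamma$ in a
smooth family of loops $\gamma^w$ at~$p$, indexed by the points $w$
near~$x$, such that $\gamma^w(r)=w$ and the variation field in the
direction $E(r)$ is~$V$. The length $\ell(w)$ has a critical point at~$x$
with value~$\pi$, and $\ell\ge2f$ by reversibility. Evaluating $\ell$ at
the points~\eqref{eq: ridge} with $y$ a multiple of~$E(r)$ gives
$$
0\le I(V,V)=\int_0^\pi\sin^2t\,\bigl(|E|^2-\la RE,E\ra\bigr)\,\d t .
$$
Since $R\ge1$, this forces $RE=E$.

Varying $\xi$ in~$S_x$ produces a $(k{-}1)$-dimensional space of Jacobi
fields that vanish at $0$, $r$ and~$\pi$. By Lemma~\ref{lem: comp}(1),
they have the form $\sin2t\,E$ with $E$ parallel and $RE=4E$. These
fields $E$ are orthogonal to the previous ones, and
$(n{-}k)+(k{-}1)=n{-}1$.
\end{proof}

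\begin{proposition}[Propagation of antipodes]\label{prop: propag}
If $p$ has an antipode of multiplicity~$k$, then every point at
distance~$r$ from~$p$ is an antipode of multiplicity~$k$.
\end{proposition}

\begin{proof}
Let $Z$ be the set of $v\in\Sigma_p$ for which $\gamma_v(r)$ is such an
antipode. It suffices to show that $Z$ is closed and open. One may assume
that $k<n$.

Let $v\in\overline Z$ and $x=\gamma_v(r)$. Then $S_x$ contains the unit
sphere of a $k$-dimensional subspace. By Proposition~\ref{prop: curv} and
continuity, the nullity of $\exp_p$ at~$rv$ is $k{-}1$, so it is at most
$k{-}1$ at all nearby points. If the convex cone over~$S_x$ had dimension
greater than~$k$, its relative interior would give points arbitrarily
near~$rv$ with nullity at least~$k$. Hence the cone equals that subspace,
and $v\in Z$.

Now let $v\in Z$, and use the coordinates $(y,z)$ at $x=\gamma_v(r)$. Let
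$\cL$ be the Legendrian sphere formed by the covectors at time~$r$ of all
the geodesics leaving~$p$. Near $S_x$, write its elements as positive
multiples of $\eta\cdot\d y+\theta\cdot\d z$ with $|\theta|=1$. By
Proposition~\ref{prop: curv}, the tangent space to~$\cL$ at a point
of~$S_x$ is the sum of the tangent space to~$S_x$ and a subspace that
projects isomorphically onto~$N$. Hence $(y,\theta)$ maps a neighborhood
of~$S_x$ in~$\cL$ diffeomorphically onto
$\{|y|<\epsilon\}\times S^{k-1}$. In what follows, $\epsilon$ is
decreased as needed.

On this neighborhood, put $h(y,\theta)=\theta\cdot z(y,\theta)$, and
extend $h$ to be positively homogeneous of degree one in~$\theta$. The
relation $\eta\cdot\d y+\theta\cdot\d z=0$ on~$\cL$ becomes
$$
z=h_\theta,\qquad\eta=-h_y .
$$
Put $\tilde h(y,\theta)=-h(y,-\theta)$ and $w=\tilde h-h$. Then
$w_\theta=z(y,-\theta)-z(y,\theta)$, and $w(0,\theta)=0$. The aim is to
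show that $w$ vanishes identically.

First, $w\ge0$. Indeed, all the points $\bigl(y,z(y,\theta)\bigr)$
satisfy $f=r$, so \eqref{eq: semiconc} gives
\be\label{eq: support}
\theta\cdot\bigl(z(y,\theta')-z(y,\theta)\bigr)
\ge-C\,\bigl|z(y,\theta')-z(y,\theta)\bigr|^2
\ee
for all unit vectors $\theta$ and~$\theta'$. At a minimum point of
$w(y,\cdot)$ on~$S^{k-1}$ one has $w_\theta=w\theta$. There,
\eqref{eq: support} with $\theta'=-\theta$ reads $w\ge-Cw^2$. Since $w$
is small, the minimum is nonnegative.

Next, Lemma~\ref{lem: comp}(2) and~\eqref{eq: coord} give
$\delta\xi\cdot\delta x\le Q_{x,\xi}(\delta x,\delta x)$ for every vector
tangent to~$\cL$. Because $\xi\cdot\delta x=0$, this inequality survives
the rescaling of~$\xi$ by a positive function. Apply it to the vectors
$\partial/\partial y^i$ and sum over~$i$. With $\mathbf e_i$ the standard
basis of $\bbR^{n-k}$, the result is
$$
-\Delta_yh\le\cQ[h],\qquad\text{where}\quad
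\cQ[h]=\sum_iQ_{(y,h_\theta),(-h_y,\theta)}
\bigl((\mathbf e_i,h_{\theta y^i}),(\mathbf e_i,h_{\theta y^i})\bigr).
$$
By~\eqref{eq: Qodd}, the same inequality at~$-\theta$ says that
$\Delta_y\tilde h\le-\cQ[\tilde h]$. Consequently,
\be\label{eq: wineq}
\Delta_yw\le\cQ[h]-\cQ[\tilde h].
\ee
The right side is a linear combination, with smooth coefficients, of the
components of $w_y$, $w_\theta$ and~$w_{\theta y}$.

Let $\bar w(y)$ be the integral of $w(y,\cdot)$ over~$S^{k-1}$ (a sum if
$k=1$). Integrate~\eqref{eq: wineq} over~$S^{k-1}$, remove the
$\theta$-derivatives by integration by parts, and put the $y$-derivatives
in divergence form. This gives
$\Delta\bar w\le\operatorname{div}\beta+b$, where $b$ and the components
of~$\beta$ are integrals of $w$ against smooth functions. Since $w\ge0$,
one has $|\beta|+|b|\le C\bar w$. By the divergence theorem, the mean
$\mu(\rho)$ of~$\bar w$ over the sphere $|y|=\rho$ satisfies
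$$
\mu'(\rho)\le C\mu(\rho)+C\int_0^\rho\mu,\qquad \mu(0)=0,\qquad\mu\ge0 .
$$
Gronwall's lemma yields $\mu\equiv0$, and hence $w\equiv0$.

Thus $z(y,-\theta)=z(y,\theta)$. Let $D_y$ be the diameter of the set
$z(y,S^{k-1})$. Applying \eqref{eq: support} with both $\theta$
and~$-\theta$ shows that this set has width at most $2CD_y^2$ in every
direction. Hence $D_y\le2CD_y^2$, so $D_y=0$ for small~$y$. It follows
that $z=z(y)$ and that $h=\theta\cdot z(y)$ and $\eta=-h_y$ are linear
in~$\theta$. For small~$y$, the whole fiber of~$\cL$ over the point
$(y,z(y))$ lies in the chosen neighborhood of~$S_x$. This fiber is
therefore the unit sphere of a $k$-dimensional subspace, and $Z$ is open.
\end{proof}

\begin{remark}[Degenerate minimum principles]
The step from \eqref{eq: wineq} to $w\equiv0$ is in the spirit of Bony's
maximum principle~\cite{Bo}, which Brendle and Schoen~\cite{BS} used in a
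different way for weakly quarter-pinched Riemannian metrics.
\end{remark}

\section{The space of geodesics}\label{sec: geod}

In this section, every point of~$M$ is assumed to have an antipode.
Cohomology has integer coefficients unless others are indicated.

\subsection{A double fibration}
By Propositions~\ref{prop: curv} and~\ref{prop: propag}, every geodesic
stops minimizing at distance~$r$ and satisfies
$\gamma(t+\pi)=\gamma(t)$. Thus $\diam(M)=r$. Along every geodesic $R$ is
parallel, with eigenvalues $1$ and~$4$ of multiplicities $n{-}k$ and
$k{-}1$. Since $\Sigma$ is connected, $k$ is constant.

By Proposition~\ref{prop: inj}, no geodesic closes before time~$\pi$.
Hence the geodesic flow makes $\Sigma$ a principal circle bundle over the
compact manifold $\Lambda$ of oriented geodesics. Let $L\to\Lambda$ be
the associated plane bundle and $e\in H^2(\Lambda)$ its Euler class. Let
$\Xi\to\Lambda$ be the bundle whose fiber at~$\gamma$ consists of the
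parallel fields $\eta$ with $R\eta=4\eta$. These fields are periodic,
since the Jacobi fields $\sin2t\,\eta$ are.

The map $v\mapsto\bigl(\gamma_v(0),\gamma_v(r)\bigr)$ takes $\Sigma$ onto
the set $P\subset M\times M$ of pairs at distance~$r$. Its differential
sends a Jacobi field $J$ to $\bigl(J(0),J(r)\bigr)$. The explicit Jacobi
fields show that it has constant rank $2n-k$, and its fibers are the
spheres~$S_x$. So $P$ is a compact submanifold of codimension~$k$. The
same formulae show that the vectors
\be\label{eq: normalP}
\bigl(0,\gamma'(r)\bigr)\qquad\text{and}\qquad
\bigl(\eta(0),\eta(r)\bigr),\quad\eta\in\Xi_\gamma,
\ee
span a complement to~$TP$. The fiber of $P\to M$ over~$p$ is the cut
locus~$C_p$, and $\Sigma_p\to C_p$ is the unit conormal bundle of~$C_p$.
The manifold $M$ is obtained by attaching a ball to~$C_p$ along this map.

If $k$ were~$1$, then $\pi_1(M)$ would be~$\bbZ/2$. Hence $k\ge2$. If
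$k<n$, the Gysin sequence of $\Sigma_p\to C_p$ and Poincar\'e duality
give
\be\label{eq: HM}
H^*(M)=\bbZ[a]/(a^{m+1}),\qquad \deg a=k,\quad n=km,\quad m\ge2,
\ee
where $a$ restricts on~$C_p$ to the Euler class of its normal bundle. By
the theorems of Adams and Adem, either $k\in\{2,4\}$ or $(k,m)=(8,2)$.
This is the Bott--Samelson argument; see \cite[Chapter~7]{Bes}.

Put $\deg\Lambda=|\la e^{n-1},[\Lambda]\ra|$. If $\omega$ is the Hilbert
form, then $\d\omega$ descends to a symplectic form on~$\Lambda$ in the
class $\pm\pi e$. So the Liouville measure
$\nu=|\omega\wedge(\d\omega)^{n-1}|/(n{-}1)!$ satisfies Weinstein's
formula~\cite{We},
\be\label{eq: Weinstein}
\nu(\Sigma)=\frac{\pi^n}{(n-1)!}\,\deg\Lambda .
\ee
Define
\be\label{eq: Dnk}
D(n,k)=\frac{2\,(n-1)!\;\Gamma(k/2)}{\Gamma(n/2)\,\Gamma\bigl((n+k)/2\bigr)}\,.
\ee
Explicitly,
$$
D(n,n)=2,\quad D(2m,2)=\binom{2m}{m},\quad
D(4m,4)=\frac1{2m+1}\binom{4m}{2m},\quad D(16,8)=78 .
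$$
The rest of this section proves the following inequality.

\begin{proposition}[Lower bound for the degree]\label{prop: lower}
One has $\deg\Lambda\ge D(n,k)$.
\end{proposition}

\begin{remark}[The Riemannian case]
For Riemannian metrics with injectivity radius equal to the diameter, the
corresponding equality is due to Weinstein, Yang and Reznikov; see the
survey~\cite{Mc}. The use of the loop space below follows Reznikov's
approach as described there. A full proof is given because the statement
is needed for Finsler metrics.
\end{remark}

When $k=n$, one only needs Weinstein's observation that $\deg\Lambda$ is
even. Reversal of geodesics is a free involution of~$\Lambda$, and $L$
descends to the quotient. A generic section of $L^{\oplus(n-1)}$ pulled
back from the quotient has an even number of zeros. Hence $\deg\Lambda$
is even, and it is nonzero by~\eqref{eq: Weinstein}.

From now on, assume~\eqref{eq: HM}. Then $n\ge4$, and $\Sigma$, $\Lambda$
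and~$P$ are simply connected.

\subsection{A sphere bundle}
Let $W\to\Lambda$ be the unit sphere bundle of $V=L\oplus\Xi$. Its fiber
is~$S^k$, and it contains $\Sigma$ as the unit circle bundle of~$L$.

\begin{lemma}\label{lem: Phi}
The projection $\pr:\Sigma\to M$ extends to a continuous map
$\Phi:W\to M$ such that $\Phi^*a$ restricts to a generator of the top
cohomology of each fiber.
\end{lemma}

\begin{proof}
For $v\in\Sigma$ over $\gamma\in\Lambda$ and $\eta\in\Xi_\gamma$ with
$|\eta|\le1$, I construct loops $c_{v,\eta}:\bbR/\pi\bbZ\to M$. For
$|\eta|\le\frac12$, put
$c_{v,\eta}(t)=\operatorname{Exp}_{\gamma_v(t)}\bigl(\epsilon\eta(t)\bigr)$,
where $\operatorname{Exp}$ belongs to an auxiliary Riemannian metric.
Since $I(\eta,\eta)=-4\pi|\eta|^2$, for small~$\epsilon$ these loops have
less energy than~$\gamma_v$ when $\eta\ne0$.

The energy on the space of $H^1$ loops is $C^{1,1}$ and satisfies the
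Palais--Smale condition~\cite{Me}, and there are no closed geodesics
shorter than~$\pi$. Its negative gradient flow therefore makes the loops
with $|\eta|=\frac12$ uniformly as short as desired. They can then be
contracted to their Riemannian centers of mass. Both operations commute
with rotation of the parameter. Use this homotopy to define $c_{v,\eta}$
for $\frac12\le|\eta|\le1$. Then
$c_{\Psi_sv,\eta}(t)=c_{v,\eta}(t+s)$, the loop $c_{v,\eta}$ is shorter
than~$\pi$ for $\eta\ne0$, and it is constant for $|\eta|=1$. Hence
$$
\Phi\bigl(\sqrt{1-|\eta|^2}\,v+\eta\bigr)=c_{v,\eta}(0)
$$
is a well-defined extension of~$\pr$.

Fix $v$, and map the fiber $W_\gamma$ to $M\times M$ by
$$
\sqrt{1-|\eta|^2}\,\Psi_tv+\eta\longmapsto
\bigl(c_{v,\eta}(0),\,c_{v,\eta}(t)\bigr).
$$
A loop through two points at distance~$r$ has length at least~$\pi$. So
this map meets~$P$ only at $(\eta,t)=(0,r)$, and it does so transversally
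by~\eqref{eq: normalP}. Its first component is null-homotopic, and its
second is~$\Phi$. Thus the intersection number~$\pm1$ is an integer
multiple of $\la\Phi^*a,[W_\gamma]\ra$.
\end{proof}

\subsection{The cohomology ring of $\Lambda$}
The Euler class of $TM$ is $(m{+}1)a^m$. The Gysin sequence of
$\Sigma\to M$ therefore gives
$$
H^{\mathrm{even}}(\Sigma)=\bbZ[a]/\bigl((m{+}1)a^m,\,a^{m+1}\bigr).
$$
It also shows that $H^{\mathrm{odd}}(\Sigma)$ is generated, as a module
over this ring, by one class $\zeta$ of degree $n{+}k{-}1$. Its
coboundary is $\partial\zeta=a\,\mathsf t$, where $\mathsf t$ is the Thom
class of~$TM$.

The Gysin sequence of $\Sigma\to\Lambda$ now shows, by induction on the
degree, that $H^*(\Lambda)$ vanishes in odd degrees below $n{+}k{-}1$ and
is free in even degrees below~$n$. By Poincar\'e duality, it vanishes in
all odd degrees and has no torsion. Consequently,
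$H^*(\Lambda)/(e)=H^{\mathrm{even}}(\Sigma)$. Moreover, integration along
the circles, written~$\int$, maps $H^{\mathrm{odd}}(\Sigma)$
isomorphically onto the annihilator of~$e$.

Choose $X\in H^k(\Lambda)$ that pulls back to~$a$ on~$\Sigma$, and let
$A$ be the polynomial ring $\bbZ[e,X]$. Then $A\to H^*(\Lambda)$ is onto.
It is injective in degrees below~$n$, and also on the multiples of~$e$ in
degree~$n$.

Put $y=\Phi^*a$. By Lemma~\ref{lem: Phi}, $H^*(W)$ is free over
$H^*(\Lambda)$ with basis $1,y$. Write
$$
y^2-sy+q=0,\qquad s\in H^k(\Lambda),\quad q\in H^{2k}(\Lambda).
$$
The involution of~$W$ that acts as $-1$ on~$\Xi$ reverses the orientation
of the fibers, so it takes $y$ to the other root $y'=s-y$. It
fixes~$\Sigma$, so $s$ and~$q$ restrict there to $2a$ and~$a^2$. They can
thus be represented by polynomials
\be\label{eq: sq}
s=2X+\sigma z,\qquad q=X^2+\tau Xz+\upsilon z^2,\qquad
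\text{where } z=e^{k/2}
\ee
and $\sigma,\tau,\upsilon\in\bbZ$. Let $h_j\in\bbZ[s,q]$ be the
polynomial $\sum_{i=0}^jy^i\,y'^{\,j-i}$. Then
$y^{m+1}=h_my-qh_{m-1}$. Since $a^{m+1}=0$, both $h_m$ and $qh_{m-1}$
vanish in $H^*(\Lambda)$.

\begin{lemma}\label{lem: ring}
One has $H^*(\Lambda)=A/(h_m,\,qh_{m-1})$.
\end{lemma}

\begin{proof}
Modulo~$e$, the two relations are $(m{+}1)X^m$ and $mX^{m+1}$. Hence the
two rings agree modulo~$e$, and there is a polynomial $g\in A$ with
$$
eg=mXh_m-(m{+}1)qh_{m-1}.
$$
It suffices to show that $g$ generates the annihilator of~$e$ in
$H^*(\Lambda)$. Indeed, the kernel $\mathfrak k$ of
$A/(h_m,qh_{m-1})\to H^*(\Lambda)$ then satisfies
$\mathfrak k=e\,\mathfrak k$, and so is zero.

The coboundary $\partial:H^{\mathrm{odd}}(\Sigma)\to H^*(W,\Sigma)$ is
injective, and $H^*(W,\Sigma)\to H^*(W)$ is injective in degrees below
$n{+}k$. Let $\hat e$ and~$\hat y$ be the relative classes that map to
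$e$ and $y-X$. The class $\hat e$ is the pullback of the Thom class
of~$L$, so $\partial\beta=\pm(\int\beta)\,\hat e$ for
$\beta\in H^{\mathrm{odd}}(\Sigma)$. By naturality,
$\partial\zeta=y\,\Phi^*\mathsf t$.

In the ring $A[y]/(y^2-sy+q)$, the ideal $\mathfrak j=(e,\,y-X)$ is a
free $A$-module on these two generators. Define an $A$-linear map
$\mathfrak j\to H^*(W,\Sigma)$ by $e\mapsto\hat e$ and
$y-X\mapsto\hat y$. It commutes with multiplication by~$y$, since this
need only be checked in the degrees $k{+}2$ and~$2k$, which are below
$n{+}k$. The element $T=(m{+}1)y^m-h_m$ lies in~$\mathfrak j$. It maps to
$\Phi^*\mathsf t$, because both classes have degree~$n$ and have image
$(m{+}1)y^m$ in $H^*(W)$. Now
$$
yT=mh_m\,(y-X)+g\,e
$$
in~$\mathfrak j$, so $\partial\zeta=g\,\hat e$. Since $g$
annihilates~$e$, it equals $\int\beta$ for some~$\beta$. The injectivity
of~$\partial$ gives $\beta=\pm\zeta$, as required.
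\end{proof}

By Lemma~\ref{lem: ring}, $A/(s,q)$ is a finitely generated abelian
group. Hence the binary forms \eqref{eq: sq} have no common zero modulo
any prime, and their resultant
$$
\kappa=\sigma^2-2\sigma\tau+4\upsilon
$$
is~$\pm1$. In particular $\sigma$ is odd. After adding a multiple of~$z$
to~$X$, one may assume that $\sigma=1$. With $\rho=1-\tau$, the
discriminant $\delta=s^2-4q$ becomes
\be\label{eq: delta}
\delta=2\rho\,sz-\kappa z^2,\qquad\text{and $\kappa=1$ if and only if
$\rho$ is odd.}
\ee

\begin{lemma}[The degree formula]\label{lem: degree}
One has
$$
\deg\Lambda=\frac4\pi\,\biggl|\int_0^\pi\sum_{i=0}^{m-1}\binom{2m-2-i}{i}
(4\rho\cos t)^{2m-2-2i}\,(4\kappa\sin^2t)^i\,\sin^2t\,\d t\,\biggr| .
$$
\end{lemma}

\begin{proof}
Substituting $z=s-2X$ turns $q$ into a quadratic in~$X$ with leading
coefficient~$\kappa$. Hence $A$ is free over $\bbZ[s,q]$, with basis
$e^i$, $e^iX$ for $0\le i<k/2$. By Lemma~\ref{lem: ring}, $H^*(\Lambda)$
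is free, with the same basis, over $\bbZ[s,q]/(h_m,qh_{m-1})$. Up to
grading, the last ring is the cohomology of the Grassmannian of planes
in~$\bbC^{m+1}$. In its top degree, $q^{m-1}$ is a generator and
$h_{2j}\,q^{m-1-j}=0$ for $1\le j\le m{-}1$. When $(s,q)=(2\cos t,1)$,
one has $h_j=\sin\bigl((j{+}1)t\bigr)/\sin t$. So an element $G(s,q)$ of
top degree equals $q^{m-1}$ times
$$
\frac2\pi\int_0^\pi G(2\cos t,1)\sin^2t\,\d t .
$$

By~\eqref{eq: delta}, $z^2=2\kappa\rho sz-\kappa\delta$. By induction,
$z^{j+1}-G_jz$ lies in $\bbZ[s,q]$, where
$$
G_j=\sum_i\binom{j-i}{i}(2\kappa\rho s)^{j-2i}(-\kappa\delta)^i .
$$
Since $e^{n-1}=e^{k/2-1}z^{2m-1}$ and $z=s-2X$, the coefficient of
$e^{k/2-1}X$ in $e^{n-1}$ is $-2G_{2m-2}$. Finally, $\delta=-4\sin^2t$
when $(s,q)=(2\cos t,1)$.
\end{proof}

\subsection{Pontryagin classes}
It remains to control the integers $\rho$ and~$\kappa$. The vertical
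tangent bundle of $W\to\Lambda$ is stably the pullback of~$V$. Its Euler
class has degree~$\pm2$ on the fibers and changes sign under the
involution used above, so it is $\pm(y-y')$. Squaring gives
\be\label{eq: Pont}
\delta=p_{k/2}(V)=e^2\,p_{k/2-1}(\Xi).
\ee
Both sides are multiples of~$e$ of degree $2k\le n$, so this identity
holds in~$A$.

\begin{proof}[Proof of Proposition~\ref{prop: lower}]
The case $k=n$ was treated above.

If $k=2$, then \eqref{eq: Pont} reads $\delta=z^2$. Hence $\rho=0$ and
$\kappa=-1$, and Lemma~\ref{lem: degree} gives
$\deg\Lambda=\binom{2m}{m}$.

If $k=4$, then $p_1(\Xi)=2\rho s-\kappa z$, which pulls back to $4\rho a$
on~$\Sigma$. Let $U$ be the normal bundle of~$P$. By the Leray--Hirsch
theorem, $H^4(P)$ has as basis the pullbacks $a_1,a_2$ of~$a$ by the two
projections. The symmetry of~$P$ gives $p_1(U)=l\,(a_1+a_2)$ for some
integer~$l$. On~$\Sigma$, both $a_1$ and~$a_2$ pull back to~$a$, and $U$
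pulls back to $\bbR\oplus\Xi$ by~\eqref{eq: normalP}. Hence $l=2\rho$.
Now $C_p$ is $3$-connected, and $U$ has Euler number~$\pm1$ on a
generator of $\pi_4(C_p)$. An oriented $4$-plane bundle over~$S^4$ with
odd Euler number has $p_1\equiv2\bmod4$~\cite{Mi}. So $\rho$ is odd, and
$\kappa=1$.

All the terms in Lemma~\ref{lem: degree} are now nonnegative, so
$\deg\Lambda$ is at least the value of the formula at $\rho=1$. There the
roots of $z^2=2sz-\delta$ are $2\cos t\pm2$, and the sum equals
$4^{2m-2}\bigl(\cos^{4m-2}\frac t2+\sin^{4m-2}\frac t2\bigr)$. Therefore
$$
\deg\Lambda\ge\frac2\pi\,4^{2m}\,
\mathrm B\bigl(2m+\tfrac12,\tfrac32\bigr)
=\frac1{2m+1}\binom{4m}{2m}.
$$

If $(k,m)=(8,2)$, use the Steenrod powers $\cP^i$ modulo~$3$. For reasons
of degree $\cP^1a=\cP^3a=0$, and $\cP^2a=2\cP^1\cP^1a=0$. By Wu's formula
\cite[\S19]{MS},
$$
p_i(V)\,(y-y')=\cP^i(y-y')=0\qquad\text{in } H^*(W;\bbF_3),\quad i=1,2,3 .
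$$
Since $y-y'=2y-s$, it follows that $p_i(V)\equiv0\bmod3$ for $i=1,2,3$.
The identity $p(V)=(1+e^2)\,p(\Xi)$ then gives $p_3(\Xi)\equiv-e^6$. Thus
$\delta\equiv-z^2\bmod3$ in~$A$. By~\eqref{eq: delta}, $3$ divides~$\rho$
and $\kappa=1$, so $\rho$ is odd and $|\rho|\ge3$.
Lemma~\ref{lem: degree} gives $\deg\Lambda=8\rho^2+6\ge78$.
\end{proof}

\section{Classification}

The opposite inequality will now be derived by integral geometry. Its
equality case leads to the main theorem.

\subsection{Two volumes}

\begin{proposition}[Upper bound for the degree]\label{prop: upper}
If every point of~$M$ has an antipode, then $\deg\Lambda\le D(n,k)$.
Equality can hold only if $F$ is Riemannian.
\end{proposition}

\begin{proof}
Let $\mu$ be the Busemann measure on~$M$, which gives each unit ball of
$F$ the volume of the Euclidean unit ball. Let
$s_n=2\pi^{n/2}/\Gamma(n/2)$ be the area of the Euclidean unit sphere.
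For $v\in\Sigma_x$, let $\varphi(v)$ be the density of~$\mu_x$ with
respect to the volume element of~$g_v$. Let $\d A_x$ be the measure
on~$\Sigma_x$ defined by the metrics~$g_v$. Then
\be\label{eq: measures}
\int_{\Sigma_x}\varphi\,\d A_x=s_n,\qquad
\varphi\,\d\nu=\d A_x\,\d\mu(x).
\ee

The number $\nu(\Sigma)$ is $n$ times the symplectic volume of the unit
codisk bundle. The Blaschke--Santal\'o inequality \cite[\S10.5]{Sc} says
that, among convex bodies symmetric about the origin, the product of the
volumes of a body and its polar is largest exactly for ellipsoids. Hence
\be\label{eq: Santalo}
\nu(\Sigma)\le s_n\,\mu(M),
\ee
with equality if and only if $F$ is Riemannian.

The Jacobi fields that vanish at time~$0$ are spanned by $n{-}k$ fields
$\sin t\,E$ and $k{-}1$ fields $\frac12\sin2t\,E$, with the $E$ parallel
and orthonormal. Put $j(t)=\sin^{n-1}t\,\cos^{k-1}t$. Since
$\inj(M)=\diam(M)=r$, polar coordinates at any point~$p$ give
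$$
\mu(M)=\int_{\Sigma_p}\int_0^r\varphi(\Psi_tv)\,j(t)\,\d t\,\d A_p(v).
$$
Integrate this over~$p$. Using \eqref{eq: measures}, the Cauchy--Schwarz
inequality, and the invariance of~$\nu$ under the flow, one obtains
$$
\mu(M)^2=\int_0^rj(t)\int_\Sigma\varphi\cdot(\varphi\circ\Psi_t)\,\d\nu\,\d t
\le\int_0^rj\,\d t\int_\Sigma\varphi^2\,\d\nu
=s_n\,\mu(M)\int_0^rj\,\d t .
$$
Together with~\eqref{eq: Santalo}, this gives
$$
\nu(\Sigma)\le s_n\,\mu(M)\le
\tfrac12\,s_n^2\,\mathrm B\bigl(\tfrac n2,\tfrac k2\bigr)
=\frac{\pi^n}{(n-1)!}\,D(n,k).
$$
The claim now follows from~\eqref{eq: Weinstein}.
\end{proof}

\subsection{Rigidity}

\begin{theorem}\label{thm: main}
Let $(M,F)$ be a complete, connected, simply connected, reversible
Finsler manifold of dimension $n\ge2$ whose flag curvature satisfies
$1\le K\le4$. Then $\inj(M)\ge\pi/2$, and exactly one of the following
holds.
\begin{enumerate}
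\item $\diam(M)>\pi/2$, and $M$ is homeomorphic to~$S^n$.
\item $\diam(M)=\pi/2$, and $F$ is Riemannian. In this case $(M,F)$ is
isometric to the round sphere of curvature~$4$ or to one of
$\bbC\bbP^m$, $\bbH\bbP^m$ $(m\ge2)$, $\bbO\bbP^2$ with its symmetric
metric.
\end{enumerate}
\end{theorem}

\begin{proof}
The injectivity radius estimate is Proposition~\ref{prop: inj}. If some
point has no antipode, then (1) holds by Proposition~\ref{prop: sphere}.
Otherwise Section~\ref{sec: geod} applies, and $\diam(M)=\pi/2$.
Propositions \ref{prop: lower} and~\ref{prop: upper} then give
$\deg\Lambda=D(n,k)$ and show that $F$ is Riemannian. A simply connected
Riemannian manifold with $1\le K\le4$ and diameter~$\pi/2$ is one of the
listed spaces, by Berger's theorem (\cite{Be}; see also
\cite[Chapter~6]{CE}).
\end{proof}

\begin{corollary}
A complete reversible Finsler manifold with $1\le K\le4$ whose universal
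cover is not homeomorphic to a sphere is a Riemannian locally symmetric
space. \qed
\end{corollary}

\begin{remark}[Constant curvature]
If $K\equiv4$, then Myers' theorem gives $\diam(M)\le\pi/2$, so
alternative~(2) holds. This recovers the theorem of Bryant~\cite{Br} and
of Kim and Min~\cite{KM} that complete reversible metrics of constant
positive flag curvature are Riemannian.
\end{remark}

\begin{remark}[Sharpness]
Alternative~(1) contains an infinite-dimensional family of non-Riemannian
metrics, for instance all small reversible perturbations of the round
metric of curvature~$2$.

The hypothesis of reversibility is also necessary. Translating the unit
balls of a Riemannian metric by a small Killing field does not change the
range of the flag curvature~\cite{FM}. This produces non-reversible, and
hence non-Riemannian, metrics with $1\le K\le4$ on each of the spaces in
alternative~(2).
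\end{remark}

\begin{thebibliography}{99}

\bibitem{BCS} D. Bao, S.-S. Chern, and Z. Shen, \emph{An Introduction to
Riemann--Finsler Geometry}, Grad. Texts in Math. 200, Springer, 2000.

\bibitem{Be} M. Berger, \emph{Les vari\'et\'es riemanniennes
$(1/4)$-pinc\'ees}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{14} (1960),
161--170.

\bibitem{Bes} A. Besse, \emph{Manifolds All of Whose Geodesics Are
Closed}, Springer, 1978.

\bibitem{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de
Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs
elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969),
277--304.

\bibitem{BS} S. Brendle and R. Schoen, \emph{Classification of manifolds
with weakly $1/4$-pinched curvatures}, Acta Math. \textbf{200} (2008),
1--13.

\bibitem{Br} R. Bryant, \emph{Geodesically reversible Finsler $2$-spheres
of constant curvature}, in Inspired by S. S. Chern, Nankai Tracts Math.
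11, World Scientific, 2006, 95--111.

\bibitem{CE} J. Cheeger and D. Ebin, \emph{Comparison Theorems in
Riemannian Geometry}, North-Holland, 1975.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the lower bound for the
injectivity radius of $1/4$-pinched Riemannian manifolds}, J. Differential
Geom. \textbf{15} (1980), 437--442.

\bibitem{Da} P. Dazord, \emph{Vari\'et\'es finsl\'eriennes en forme de
sph\`eres}, C. R. Acad. Sci. Paris S\'er. A \textbf{267} (1968), 353--355.

\bibitem{DH} S. Deng and Z. Hou, \emph{On symmetric Finsler spaces},
Israel J. Math. \textbf{162} (2007), 197--219.

\bibitem{Du} C. Dur\'an, \emph{A volume comparison theorem for Finsler
manifolds}, Proc. Amer. Math. Soc. \textbf{126} (1998), 3079--3082.

\bibitem{Fo} P. Foulon, \emph{Curvature and global rigidity in Finsler
manifolds}, Houston J. Math. \textbf{28} (2002), 263--292.

\bibitem{FM} P. Foulon and V. Matveev, \emph{Zermelo deformation of
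Finsler metrics by Killing vector fields}, Electron. Res. Announc. Math.
Sci. \textbf{25} (2018), 1--7.

\bibitem{Ki} C.-W. Kim, \emph{Locally symmetric positively curved Finsler
spaces}, Arch. Math. \textbf{88} (2007), 378--384.

\bibitem{KM} C.-W. Kim and K. Min, \emph{Finsler metrics with positive
constant flag curvature}, Arch. Math. \textbf{92} (2009), 70--79.

\bibitem{KY} C.-W. Kim and J.-W. Yim, \emph{Finsler manifolds with
positive constant flag curvature}, Geom. Dedicata \textbf{98} (2003),
47--56.

\bibitem{KS} W. Klingenberg and T. Sakai, \emph{Injectivity radius
estimate for $1/4$-pinched manifolds}, Arch. Math. \textbf{34} (1980),
371--376.

\bibitem{Ko} K. Kondo, \emph{Grove--Shiohama type sphere theorem in
Finsler geometry}, arXiv:1302.6116.

\bibitem{Ma} V. Matveev, \emph{There exist no locally symmetric Finsler
spaces of positive or negative flag curvature}, C. R. Math. Acad. Sci.
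Paris \textbf{353} (2015), 81--83.

\bibitem{Mc} B. McKay, \emph{Summary of progress on the Blaschke
conjecture}, arXiv:1309.1326.

\bibitem{Me} F. Mercuri, \emph{The critical points theory for the closed
geodesics problem}, Math. Z. \textbf{156} (1977), 231--245.

\bibitem{Mi} J. Milnor, \emph{On manifolds homeomorphic to the
$7$-sphere}, Ann. of Math. (2) \textbf{64} (1956), 399--405.

\bibitem{MS} J. Milnor and J. Stasheff, \emph{Characteristic Classes},
Princeton University Press, 1974.

\bibitem{Ra1} H.-B. Rademacher, \emph{A sphere theorem for non-reversible
Finsler metrics}, Math. Ann. \textbf{328} (2004), 373--387.

\bibitem{Ra2} H.-B. Rademacher, \emph{Nonreversible Finsler metrics of
positive flag curvature}, in A Sampler of Riemann--Finsler Geometry, MSRI
Publ. 50, Cambridge University Press, 2004, 261--302.

\bibitem{Sc} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski
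Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sh} Z. Shen, \emph{Lectures on Finsler Geometry}, World
Scientific, 2001.

\bibitem{We} A. Weinstein, \emph{On the volume of manifolds all of whose
geodesics are closed}, J. Differential Geom. \textbf{9} (1974), 513--517.

\end{thebibliography}

\end{document}
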